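\documentclass[11pt,a4paper]{amsart}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\cc}[1]{\mathcal{#1}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Area}{Area}

\title[The Thomas--Yau conjecture for spheres in K3 surfaces]{The Thomas--Yau conjecture for positive Lagrangian spheres in K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Special Lagrangian, positive Lagrangian, Hamiltonian isotopy, K3 surface, Dehn twist, stability}
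\subjclass[2020]{53D12 (Primary) 53C38, 53D37, 14J28 (Secondary)}

\begin{document}

\begin{abstract}
We prove that a positive, or almost calibrated, Lagrangian sphere in a Ricci-flat K3 surface is Hamiltonian isotopic to a special Lagrangian if and only if it is stable. This is the existence conjecture of Thomas and Yau for such spheres, with stability expressed by exact triangles in the Fukaya category. No symmetry, smallness or rationality is assumed. The main step shows that positive spheres which are isomorphic in the Fukaya category are Hamiltonian isotopic. The proof removes the degenerations of a continuity method by flops, and computes the resulting monodromy from Floer cohomology.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
Let $(X,\omega,\Omega)$ be a Calabi--Yau manifold. An oriented Lagrangian $L\subset X$ is \emph{positive}, or almost calibrated, if $\re\Omega|_L>0$. It is \emph{special} if $\Omega|_L$ has constant phase. Thomas~\cite[Conjecture~5.2]{Tho} and Thomas--Yau~\cite{TY} predicted that $L$ is Hamiltonian isotopic to a special Lagrangian exactly when it is stable. This existence problem motivates the variational theory of positive Lagrangians~\cite{Sol} and the cobordism framework of Kapota--Solomon~\cite{KS1}. Joyce~\cite{Joy} and Li~\cite{Li} express stability through exact triangles in the Fukaya category, and ask only for a special Lagrangian isomorphic to $L$ in that category.

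The Hamiltonian isotopy statement has been proved for symmetric Lagrangians in some non-compact spaces, notably by Lotay--Oliveira~\cite{LO} for circle-invariant Lagrangians in Gibbons--Hawking spaces. The closest result in the compact case is due to Stoppa~\cite{Sto}. Near certain large complex structure limits of K3 surfaces, he uses mirror symmetry to show that the sphere mirror to the structure sheaf, if stable, is isomorphic to a special Lagrangian. Kapota--Solomon~\cite{KS2} construct Harder--Narasimhan filtrations of positive Lagrangians conditionally on two analytic conjectures.

Here we treat every positive sphere in every Ricci-flat K3 surface, and we obtain a Hamiltonian isotopy. By hyperk\"ahler rotation~\cite{HL} and Riemann--Roch, the homology class of such a sphere $L$ contains a special Lagrangian cycle, generically a smooth sphere $L_0$. However, squared Dehn twists can produce infinitely many Hamiltonian isotopy classes in one homology class~\cite{SeiGr}. The difficulty is to recognize when $L$ is isotopic to $L_0$. Floer cohomology can distinguish spheres, but it does not by itself construct isotopies. Indeed, Sheridan--Smith~\cite[Question~7]{SS} ask whether a K3 surface can contain isomorphic Lagrangian spheres that are not Hamiltonian isotopic. We show that this does not happen for positive spheres.

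The sphere $L$ is holomorphic for an almost complex structure all of whose curves are Lagrangian. Deforming this structure to an integrable one gives a continuity method; compare~\cite[Section~4.2]{Li}. Along the way the sphere may break. We modify the family of structures by flops until it no longer does, at the cost of a monodromy made of squared Dehn twists. The flops are performed in the order in which a ray $a+t[L]$ of symplectic classes meets certain walls. On each wall, an area estimate shows that all the flops take place along isotopic spheres. Their twists therefore cancel in pairs, and Floer cohomology detects the one that may remain.

We use several established ideas: the relation between flops and Dehn twists~\cite{BR,SeiLec}, inflation~\cite{LM}, duality between taming forms and positive currents~\cite{Sul}, and the deformation of stability through spherical objects~\cite{Bri,HMS}. We also rely on the theorem of Entov--Verbitsky~\cite{EV}, extending~\cite{SS}, on Lagrangian tori of Maslov class zero.

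\subsection{Statements of results}
Throughout, $X$ is a K3 surface with Ricci-flat K\"ahler form $\omega$ and holomorphic volume form $\Omega=\alpha+i\beta$, where $\alpha^2=\beta^2=\omega^2$. Lagrangian spheres are embedded. A \emph{grading} of an oriented Lagrangian $L$ is a function $\theta_L$ with $\Omega|_L=e^{i\theta_L}\mathrm{vol}_L$. A positive sphere is graded by $|\theta_L|<\pi/2$, and its \emph{phase} is
\[
\phi(L)=\arg\int_L\Omega\in(-\pi/2,\pi/2).
\]
We write $\simeq$ for Hamiltonian isotopy and $\tau_S$ for the Dehn twist along $S$. Lagrangian isotopies of spheres and symplectic isotopies of $X$ are Hamiltonian. We identify $H_2(X)$ with $H^2(X)$. A \emph{root} is an integral class $\delta$ with $\delta^2=-2$, and $R_\delta B=B+(B\cdot\delta)\delta$ is the associated reflection.

Let $\cc D$ be the derived Fukaya category of $(X,\omega)$ over the algebraically closed Novikov field. We use the following standard properties~\cite{SeiQ,SS,Oh}.
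\begin{itemize}
\item Morphism spaces are finite dimensional, and $\Hom^i(E,E')$ is dual to $\Hom^{2-i}(E',E)$.
\item Graded spheres define objects, up to isomorphism depending only on the graded isotopy class, with $\Hom^*=HF^*$ and $HF^*(S,S)=H^*(S^2)$.
\item The homology class is defined on objects, is additive in exact triangles, and satisfies $\chi(E,E')=-[E]\cdot[E']$.
\item The spheres $\tau_S^{\pm1}L$ lie in the triangulated subcategory generated by $S$ and $L$, and $\tau_SS=S[-1]$.
\end{itemize}

\begin{definition}\label{def:stable}
A positive sphere $L$ is \emph{stable} if $\phi(S)<\phi(L)$ for every exact triangle
\[
S\to L\to Q\to S[1]
\]
in which $S$ is a positive sphere and $Q$ is a nonzero iterated extension of positive spheres.
\end{definition}

The following is our main result.

\begin{theorem}\label{thm:main}
For a positive Lagrangian sphere $L\subset X$ the following are equivalent.
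\begin{enumerate}
\item $L$ is Hamiltonian isotopic to a special Lagrangian.
\item $L$ is stable.
\item $HF^0(S,L)=0$ for every graded special Lagrangian sphere $S$ with $\theta_S\geq\phi(L)$ and $[S]\neq[L]$.
\end{enumerate}
The special Lagrangian in \textup{(1)} is unique.
\end{theorem}

It follows from the next two theorems. The first is the geometric core of the paper.

\begin{theorem}\label{thm:isotopy}
Two positive Lagrangian spheres that are isomorphic in $\cc D$ are Hamiltonian isotopic.
\end{theorem}

Let $\cc C$ be the space of normalized holomorphic volume forms of complex structures for which $\omega$ is a Ricci-flat K\"ahler form. Let $\cc C_0$ be the component of $\Omega$.

\begin{theorem}\label{thm:HN}
Every positive sphere $L$ is special for some form in $\cc C_0$. Moreover, $L$ has a filtration in $\cc D$ whose factors $S_1,\dots,S_m$, starting from the subobject, are spheres special for $\Omega$, with
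\[
\sup\theta_L\geq\theta_{S_1}\geq\dots\geq\theta_{S_m}\geq\inf\theta_L.
\]
\end{theorem}

Together they give a criterion that involves no Floer theory.

\begin{corollary}
Let $L$ be a positive sphere. Suppose $[L]$ is not a sum of two or more roots $\delta$ with $\int_\delta\omega=0$ and $\arg\int_\delta\Omega\in[\inf\theta_L,\sup\theta_L]$. Then $L$ is Hamiltonian isotopic to a special Lagrangian.
\end{corollary}

\begin{remark}
Thomas originally defined stability by Lagrangian connected sums. Definition~\ref{def:stable} follows the later categorical formulation, and it tests only subobjects that are spheres. So the existence statement also holds for any notion that tests more triangles. We make no claim about higher genus, about convergence of mean curvature flow, or about positivity during the isotopy.
\end{remark}

\subsection{Outline}
Section~\ref{sec:skew} studies almost complex structures whose curves are Lagrangian and proves the area estimate. Section~\ref{sec:flops} constructs the flops, computes their monodromy (Theorem~\ref{thm:normal}) and deduces Theorem~\ref{thm:isotopy}. Section~\ref{sec:stab} proves Theorems~\ref{thm:HN} and~\ref{thm:main}. Appendix~\ref{app} establishes the form of inflation that we need.

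\section{Skew almost complex structures}\label{sec:skew}

\subsection{Skew structures and gradings}
A tuple of $2$-forms on $X$ is \emph{definite} if the matrix of its wedge products is everywhere positive definite. A definite pair $(\eta_1,\eta_2)$ spans the anti-invariant forms of an almost complex structure $J(\eta_1,\eta_2)$, unique up to sign. Its complex lines are the planes on which both forms vanish. A third form tames one of the two signs exactly when the triple is definite. The sign will always be fixed by a taming form or by continuity. A cohomology class \emph{tames} $J$ if it contains a closed taming form.

\begin{definition}
An almost complex structure $J$ is \emph{skew} if $\omega(J\cdot,J\cdot)=-\omega$. In this case put $F_J=\omega(J\cdot,\cdot)$.
\end{definition}

The form $F_J+i\omega$ trivializes the canonical bundle of $J$, and all $J$-curves are Lagrangian. Choose a $J$-compatible form $\kappa$, not necessarily closed, with $\kappa^2=\omega^2$. Then $\kappa+iF_J$ is a complex volume form for an $\omega$-compatible almost complex structure. So it defines gradings, and these are transported along paths of skew structures. We grade $J$-curves by $\theta=0$. A graded Lagrangian is \emph{above} $J$ if $0<\theta<\pi$, and \emph{below} $J$ if $-\pi<\theta<0$. These notions do not depend on $\kappa$, because $\theta\in\pi\bb Z$ exactly where $F_J$ restricts to zero.

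For example, $F_J=\im(e^{-i\theta}\Omega)$ defines an integrable $J$ with K\"ahler form $\re(e^{-i\theta}\Omega)$. Its curves are the special Lagrangians of phase $\theta$.

\begin{lemma}\label{lem:degree}
Let $S,L$ be graded spheres.
\begin{enumerate}
\item If $HF^i(S,L)\neq0$, then $\inf\theta_S-\sup\theta_L\leq i\pi\leq\sup\theta_S-\inf\theta_L+2\pi$.
\item Let $L$ be $J$-holomorphic. Then $HF^*(S,L)$ lies in degrees $1,2$ if $S$ is above $J$, and in degrees $0,1$ if $S$ is below $J$. In the latter case $[S]\cdot[L]<0$ implies $HF^0(S,L)\neq0$.
\item If $S\neq L$ are special and $\theta_S\geq\theta_L$, then $HF^{\leq0}(S,L)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
A transverse intersection has degree $(\theta_S-\theta_L+\vartheta_1+\vartheta_2)/\pi$, where $\vartheta_1,\vartheta_2\in(0,\pi)$ are the angles between the tangent planes~\cite{TY,Joy}. This gives (1), and (2) follows using the Euler characteristic. In (3) only the case of equal phases remains. Then $S,L$ are distinct holomorphic curves. Small translations in holomorphic Darboux charts make all intersections transverse and of degree $1$.
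\end{proof}

\subsection{Holomorphic spheres}
Let $J$ be skew. By adjunction~\cite{MS}, a simple $J$-sphere has square at least $-2$, with equality exactly when it is embedded. By positivity of intersections, an embedded $J$-sphere is the only simple $J$-sphere in its class. A \emph{$B$-cycle} is a finite sum of simple $J$-spheres, possibly repeated, with total class $B$. Its \emph{type} is the unordered list of the classes of the summands.

We use Gromov compactness in the following form~\cite{IS}. If $J_k\to J$ in $C^0$, then $J_k$-cycles of bounded area subconverge, in homology and in the Hausdorff sense, to a $J$-cycle. Their types are eventually obtained by merging entries of the type of the limit. For smooth families, convergence of embedded spheres to a single embedded sphere is smooth.

\begin{lemma}\label{lem:deform}
Let $J_p$ be a smooth family of skew structures with taming $2$-forms $\kappa_p$, and put $F_p=F_{J_p}$. Let $C$ be an embedded $J_{p_0}$-sphere. For $p$ near $p_0$ there is a unique pair $(C_p,e(p))$ near $(C,0)$, consisting of a Lagrangian sphere and a number, such that
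\[
F_p|_{C_p}=e(p)\,\kappa_p|_{C_p}.
\]
It depends smoothly on $p$. If a directional derivative of $F_p|_C$ at $p_0$ is a negative area form, then the same derivative of $e$ is negative.
\end{lemma}

\begin{proof}
Nearby Lagrangians are graphs of exact forms $dh$. The corresponding normal field $v$ satisfies $i_v\omega|_C=dh$ and $i_vF|_C=dh\circ J$. So the linearization in $(h,e)$ is $Dh-e\kappa|_C$, where
\[
Dh=d(dh\circ J)+i_vdF|_C.
\]
The operator $D$ is elliptic, has index zero, and has no term of order zero. By the maximum principle, its kernel consists of the constants and its image contains no nowhere vanishing form. The implicit function theorem now applies modulo constants. The last assertion follows by differentiating the equation.
\end{proof}

For $\psi\in C^\infty(X)$ put $J_\psi=J(\omega,\beta-\psi\alpha)$, tamed by $\alpha$. A positive Lagrangian $L$ is $J_\psi$-holomorphic exactly when $\psi|_L=\tan\theta_L$.

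\begin{lemma}\label{lem:generic}
For a dense set of $\psi$, none of the structures $J_{\psi+c}$, $c\in\bb R$, has two distinct simple spheres.
\end{lemma}

\begin{proof}
Consider tuples $(\psi,c,y_1,y_2,u_1,u_2)$ in which $u_i$ is a simple sphere for $J(\omega-y_i\alpha,\beta-(\psi+c)\alpha)$ with $\int u_i^*\omega=0$, and the two images differ. Integration forces $y_i=0$. For fixed $\psi$, the index modulo reparametrization is $-2-2+3=-1$. By the Sard--Smale argument~\cite[Chapter~3]{MS}, it suffices to show that the universal linearization is onto.

Consider the component of a cokernel element along $u_i$. It annihilates tangential directions, since $\bar\partial$ is onto on $TS^2$. On the immersed locus, the normal part of the linearization is the pullback of
\[
(v,\dot y,\dot\psi)\longmapsto\bigl(d\,i_v\omega-\dot y\alpha,\ \cc L_v(\beta-(\psi+c)\alpha)-\dot\psi\alpha\bigr).
\]
So the cokernel element is a pair of functions $(\zeta_1,\zeta_2)$ there. Varying $\psi$ near injective points off the other sphere gives $\zeta_2=0$. Varying $v$ then gives $d\zeta_1=0$, and varying $y_i$ gives $\zeta_1=0$.
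\end{proof}

\subsection{Spheres for a pair of closed forms}
The structures in this subsection are not assumed to be tamed by any closed form.

\begin{lemma}\label{lem:null}
Let $K$ be skew. No simple $K$-sphere is null-homologous, and no two embedded $K$-spheres have opposite classes.
\end{lemma}

\begin{proof}
By~\cite[Theorem~1.1]{EV}, a Lagrangian torus of Maslov class zero in a K\"ahler K3 surface has nonzero homology class. Suppose that $C$ is a sphere, or a union of two spheres, violating the lemma. We smooth it to a null-homologous torus of this kind.

By adjunction and positivity of intersections, each singular point of $C$ is a node, a tangency of multiplicity two, or an ordinary cusp. Center Darboux coordinates there, with $\omega=\im(dz\wedge dw)$ and $K$ standard at the origin. At a node, make the branches tangent to the axes. At a tangency, make one branch $\{w=0\}$. The other is then $w=bz^2+O(|z|^3)$ with $b\neq0$. At a cusp, the Cauchy--Riemann equation makes the $3$-jet of a parametrization holomorphic. So we may take it to be $(t^2+O(|t|^3),\,bt^3+O(|t|^4))$, and $b\neq0$ because the cusp is ordinary~\cite{MW}.

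Dilate $(z,w)$ with weights $(1,1)$, $(1,2)$ or $(2,3)$ respectively. This multiplies $\omega$ by a constant. In the limit, $K$ converges locally uniformly to the standard structure. Away from the origin, $C$ converges smoothly to $\{f=0\}$, where $f$ is $zw$, $w(w-bz^2)$ or $w^2-b^2z^3$.

For small imaginary $\nu$, a residue computation shows that $\im(w\,dz)$ has zero periods on the boundary circles of the Milnor fiber $\{f=\nu\}$. The same holds for the corresponding circles of $C$, which bound Lagrangian discs. Near these circles, both surfaces are therefore graphs of small exact forms over $\{f=0\}$. A cutoff replaces the singular part of $C$ by the Milnor fiber.

The result is a connected, oriented, embedded, null-homologous Lagrangian, hence a torus. Choose $\kappa$ nearly standard in the dilated charts. The phase relative to $K$ is then small on the new pieces and zero elsewhere. So the Maslov class vanishes, a contradiction.
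\end{proof}

\begin{prop}\label{prop:persist}
Let $\alpha_s$, $s\in[0,1]$, be a smooth path of closed cohomologous forms with $(\omega,\alpha_s)$ definite, and put $K_s=J(\omega,\alpha_s)$. Suppose that the integral classes annihilated by $[\alpha_s]$ are the multiples of a root $\delta$. Then each $K_s$ has at most one simple sphere, which is embedded and has class $\pm\delta$. If $K_0$ has one, then so does every $K_s$, and these spheres form a Lagrangian isotopy.
\end{prop}

\begin{proof}
By adjunction a simple $K_s$-sphere has class $0$ or $\pm\delta$, so the first claim follows from Lemma~\ref{lem:null}. Existence is an open condition by Lemma~\ref{lem:deform}, since $\int_\delta\alpha_s=0$ forces $e=0$. To see that it is closed, we bound the area of a smooth family $C_s$ of such spheres.

Write $\dot\alpha_s=d\zeta_s$ with $\zeta_s$ bounded, and let $v$ be the normal velocity of $C_s$. The forms $i_v\omega$ and $i_v\alpha_s+\zeta_s$ are closed on $C_s$, hence exact. Therefore
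\[
\int_{C_s}i_v\omega\wedge i_v\alpha_s=-\int_{C_s}i_v\omega\wedge\zeta_s.
\]
Now $\alpha_s=f\omega+gF_{K_s}$ for functions $f,g$ with $g$ nowhere zero. So the integrand on the left has a fixed sign and is uniformly comparable to $|v|^2$. It follows that
\[
\|v\|_{L^2(C_s)}\leq \mathrm{const}\cdot\Area(C_s)^{1/2}.
\]
Choose a smooth family of $K_s$-compatible forms $\kappa_s$, and measure area by $\int_{C_s}\kappa_s$. Then
\[
\Bigl|\frac{d}{ds}\Area(C_s)\Bigr|=\Bigl|\int_{C_s}\dot\kappa_s+i_vd\kappa_s\Bigr|\leq\mathrm{const}\cdot\Area(C_s).
\]
Thus the areas stay bounded. By the first claim, every limit cycle is a single embedded sphere.
\end{proof}

\section{Flops and Hamiltonian isotopy}\label{sec:flops}

The following normal form is the main result of this section.

\begin{theorem}\label{thm:normal}
Let $A$ be the class of a special Lagrangian sphere $L_0$, and let $\cc S$ be a finite set of positive spheres of class $A$. There are graded spheres $S_1,\dots,S_N$, each special for some form in $\cc C_0$, and numbers $b_j\in\{0,1\}$ with the following property. For $L\in\cc S$ define $P_0=\mathrm{id}$ and
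\[
P_j=P_{j-1}\circ\tau_{S_j}^{2(b_j-n_j)},\qquad
n_j=\begin{cases}0&\text{if }HF^0(P_{j-1}S_j,L)=0,\\1&\text{otherwise.}\end{cases}
\]
Then $L\simeq P_NL_0$.
\end{theorem}

\subsection{Setup and notation}
Fix $L\in\cc S$, and extend $\tan\theta_L$ to a function $\psi$ on $X$. By Lemma~\ref{lem:deform}, after a small isotopy of $L$ we may assume that $\psi$ is as in Lemma~\ref{lem:generic}. Our initial family is
\[
J_p=J_{\lambda\psi+c},\qquad p=(\lambda,c)\in\Sigma:=[0,1]\times\bb R.
\]
On an $A$-cycle for $J_p$, the integral of $(\lambda\psi+c)\alpha$ equals $\int_A\beta$. This bounds $c$. So the set $W_0$ of $p$ admitting an $A$-cycle is compact, and only finitely many types of $A$-cycles occur.

Over $\partial\Sigma$ every $A$-cycle is a single embedded sphere. For $\lambda=1$ this follows from the choice of $\psi$, since $A$ is primitive. For $\lambda=0$ the number $c$ is determined, so $W_0$ has just one point $p_0$ there. An $A$-cycle at $p_0$ meets $L_0$ negatively, so it contains $L_0$ and hence equals it. The sphere $L$ lies over $p_1=(1,0)$.

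Let $\cc T$ be the smallest set of types that contains those occurring for all $L\in\cc S$ and is closed under two operations:
\begin{enumerate}
\item merge two entries;
\item if a root $\delta$ with $k=-A\cdot\delta>0$ occurs at least $k$ times, delete $k$ copies of it and apply $R_\delta$ to the remaining entries.
\end{enumerate}
Both operations preserve the sum $A$ and shorten the list. Hence $\cc T$ is finite.

Choose a class $a$ near $[\alpha]$ which is injective as a map $H_2(X;\bb Z)\to\bb R$ and tames $J_p$ for $p$ near $W_0$, for all $L\in\cc S$. Put
\[
a_t=a+tA,\qquad t_\infty=\tfrac12\,a\cdot A.
\]
If $a_t$ annihilates integral classes $B,B'$, then $a$ annihilates $(A\cdot B')B-(A\cdot B)B'$, so this class is zero. Also $A\cdot B\neq0$ unless $B=0$. Thus the integral kernel of $a_t$ has rank at most one. For $t=t_\infty$ it is $\bb ZA$.

Let $t_1<\dots<t_N$ be the times in $(0,t_\infty)$ at which $a_t$ annihilates a root occurring in $\cc T$. Let $\delta_j$ be the generator of the kernel at $t_j$ with $A\cdot\delta_j<0$. Choose
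\[
0=s_0<t_1<s_1<\dots<t_N<s_N<t_\infty.
\]

\begin{definition}
A \emph{family} over an open set $O\subset\Sigma$ is a symplectic bundle with fiber $(X,\omega)$, a smooth fiberwise skew structure $J_p$, and a locally constant marking of the homology lattices of the fibers by $H_2(X;\bb Z)$. It is \emph{$j$-admissible} if:
\begin{enumerate}
\item $a_{s_j}$ tames every $J_p$;
\item the set $W$ of $p$ admitting an $A$-cycle is compact, and all $A$-cycles have type in $\cc T$;
\item $O$ contains $W_0\cap\partial\Sigma$, and the family is the initial one near $O\cap\partial\Sigma$.
\end{enumerate}
\end{definition}

The initial family is $0$-admissible over a neighborhood of $W_0$.

\subsection{The local model}
Let $S$ be the oriented unit sphere and let $r$ be the length function on $T^*S$. On $T^*S\setminus S=(0,\infty)\times SO(3)$ take invariant forms $\sigma_1,\sigma_2,\sigma_3$ with $d\sigma_1=\sigma_2\wedge\sigma_3$ and cyclically. Choose them so that $\omega=d(r\sigma_1)$ and $d\sigma_2$ is the pullback of the area form of $S$. For a complex function $g(r)$ put
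\[
\eta_g=d(\re g\cdot\sigma_2+\im g\cdot\sigma_3).
\]
With $\sigma=\sigma_1\wedge\sigma_2\wedge\sigma_3$ we have
\begin{equation}\label{eq:wedge}
\omega^2=d(r^2)\wedge\sigma,\qquad\omega\wedge\eta_g=0,\qquad\eta_g\wedge\eta_h=d\re(g\bar h)\wedge\sigma.
\end{equation}
If $g$ extends smoothly with $g(-r)=\overline{g(r)}$, then $\eta_g$ is smooth across $S$, and $\eta_g|_S$ is $g(0)$ times the area form.

For $u\in\bb R$ let $J^u$ be the skew structure with form $F^u=\eta_{u+ir}$. The triple $(\omega,\eta_r,F^0)$ is the flat hyperk\"ahler triple of $\bb C^2/\pm1$, and $(T^*S,J^0)$ is the minimal resolution. The zero section and the fibers are $J^0$-holomorphic. The zero section is above $J^u$ for $u>0$ and below it for $u<0$. For $u\neq0$ put
\begin{equation}\label{eq:h}
h_u=\frac{r(r-iu)}{\sqrt{r^2+u^2}}.
\end{equation}
By~\eqref{eq:wedge}, $\eta_{h_u}$ is a K\"ahler form for $J^u$ that vanishes on $S$; it is the Eguchi--Hanson form. Away from $r=0$ we have $h_u\to r$ as $u\to0$.

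The normalized geodesic flow through an angle $\varphi(r)$ preserves $\omega$. In the appropriate direction, it carries $\eta_g$ to $\eta_{e^{i\varphi}g}$. Given $\ep>0$, let $\tau^u$ be this map for
\[
\varphi=2\rho(r)\arctan(u/r),
\]
where $\rho$ equals $1$ for $r\leq\ep$ and is supported in $r<2\ep$. Then $\tau^u_*J^u=J^{-u}$ on $r\leq\ep$. Away from $S$ the map $\tau^u$ is smooth in $u$, and $\tau^0=\mathrm{id}$. For $u\neq0$ it is a model Dehn twist or the inverse of one, and $\tau^{-u}=(\tau^u)^{-1}$. If $u>0$, then $\tau^uS$ is above $J^{-u}$ while $S$ is below. Hence $\tau^uS=S[1]$, and $\tau^u=\tau_S^{-1}$ for $u>0$.

\begin{definition}\label{def:flop}
Let $J'$ be a family over $O$, and let $\Gamma\subset O\setminus\partial\Sigma$ be a smooth curve, closed in $O$, with a defining function $u$. Suppose that near $\Gamma$ there is a smooth family of Weinstein charts $\{r\leq2\ep\}$ around spheres $S_p$ of class $\delta$, defined up to $SO(3)$, in which $J'_p=J^{u(p)}$. Then $\tau^{u(p)}_*J'_p$ is smooth in $p$ across $\Gamma$, since it equals $J^{-u(p)}$ near $S_p$. The \emph{flop} $J^+$ is obtained by gluing this family near $\Gamma$ to $J'|_{O\setminus\Gamma}$ by the maps $\tau^{u(p)}$. Near $\Gamma$ the marking is composed with $R_\delta$.
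\end{definition}

So the flop changes nothing over $O\setminus\Gamma$. Over $\Gamma$ it keeps each fiber and reflects the marking. Along a path crossing $\Gamma$ from $u>0$ to $u<0$, symplectic parallel transport acquires a factor $\tau_{S_p}^{-2}$. In the opposite direction the factor is $\tau_{S_p}^2$. These twists carry their standard gradings, because nothing changes outside the charts.

\subsection{Flopping an admissible family}

\begin{prop}\label{prop:flop}
Let $J$ be a $(j-1)$-admissible family. After a $C^0$-small change away from $\partial\Sigma$ and a restriction to an open subset, it becomes a family $J'$ as in Definition~\ref{def:flop}, with $\delta=\delta_j$, such that:
\begin{enumerate}
\item the flop $J^+$ is $j$-admissible;
\item $a_{t_j}$ tames $J'_p$ for all $p\notin\Gamma$, and for such $p$ near $\Gamma$ the taming form can be chosen to vanish on $S_p$.
\end{enumerate}
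\end{prop}

\begin{proof}
Let $p\in W$. The class $a_{t_j}$ is positive on each embedded component of an $A$-cycle at $p$, except one of class $\delta$. So Corollary~\ref{cor:inflate} gives
\begin{equation}\label{eq:star}
\begin{gathered}
a_{t_j}\cdot[T]>0\text{ for every nonzero closed positive current }T,\\
\text{unless $T$ is a multiple of a $J_p$-sphere of class }\delta.
\end{gathered}
\end{equation}
In particular, every $\delta$-cycle over $W$ is a single embedded sphere. The set $Y$ of $p\in W$ having one is compact. It misses $\partial\Sigma$, because $A\cdot\delta<0$ and $A\neq\delta$.

\emph{Step 1: the normal form.}
Choose smoothly varying taming forms $\kappa_p$ in the class $a_{s_{j-1}}$. On a neighborhood of $Y$, Lemma~\ref{lem:deform} gives spheres $S_p$ and numbers $e(p)$ such that $S_p$ is holomorphic for $J(\omega,F_p-e(p)\kappa_p)$. Choose round metrics in their conformal classes and complex complements to their tangent bundles. Both choices are contractible, and the complements are Lagrangian. Take Weinstein charts whose fibers are tangent to these complements. In such a chart $J(\omega,F_p-e(p)\kappa_p)$ agrees with $J^0$ along $S_p$.

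Fix a cutoff $\rho_1$ equal to $1$ near $Y$, with compact support in this neighborhood and away from $\partial\Sigma$. Let $\ep$ be small. Let $\rho_2$ equal $1$ on $[-\ep/2,\ep/2]$ with support in $(-\ep,\ep)$, and let $\rho_3$ equal $1$ for $r\leq2\ep$ with support in $r<3\ep$. Put $u=e-\nu$, where $\nu$ is a regular value of $e$ with $|\nu|<\ep/4$. Define $J'_p=J(\omega,F'_p)$ by
\[
F'_p=F_p+\rho_1(p)\,\rho_2(e(p))\,\rho_3(r)\,\bigl(F^{u(p)}-F_p\bigr).
\]
Then $J'-J=O(\ep)$ uniformly.

Restrict to a fixed compact neighborhood of $W$. By compactness, the following hold for small $\ep$. The forms $\kappa_p$ tame $J'_p$. The set $W'$ where $J'$ has an $A$-cycle lies in the interior of the neighborhood, and these cycles have type in $\cc T$. Hence~\eqref{eq:star} holds for $J'$ on $W'$. Finally, if $p\in W'$ has a $J'_p$-sphere $C$ of class $\delta$, then $\rho_1=1$ near $p$ and $C$ lies in a Weinstein neighborhood of $S_p$.

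Every Lagrangian sphere in $T^*S^2$ is Lagrangian isotopic to the zero section~\cite{Hind}. So $C\simeq S_p$, and $HF^*(S_p,C)$ is nonzero in two degrees that differ by $2$. By Lemma~\ref{lem:degree}(2), $F'_p|_{S_p}$ must vanish somewhere. If $|e(p)|\geq\ep/2$, this form everywhere has the sign of $e(p)$. Otherwise it is $u(p)$ times an area form. Therefore $u(p)=0$.

Let $V$ be the open set where $|e|<\ep/2$ and $\rho_1$ is locally $1$. The points outside $V$ that have a $\delta$-cycle form a closed set disjoint from $W'$, and we delete them from the base. Then $\Gamma=V\cap\{u=0\}$ is as in Definition~\ref{def:flop}. No point of $W'\setminus\Gamma$ has a sphere of class $\delta$.

\emph{Step 2: admissibility.}
Put $k=-A\cdot\delta$. For $p\in\Gamma$, an $A$-cycle of $J^+_p$ is a cycle of $J'_p$ of class $R_\delta A=A-k\delta$. Adding $kS_p$ to it gives an $A$-cycle of $J'_p$. So its type lies in $\cc T$, by the second operation. Also, the set $W^+$ where $J^+$ has an $A$-cycle is a closed subset of $W'$, hence compact.

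For $p\in W^+\setminus\Gamma$, no component has class $\delta$, so $a_{s_j}$ tames $J^+_p$ by Corollary~\ref{cor:inflate}. Let $p\in W^+\cap\Gamma$. For small $x>0$ consider
\[
R_\delta\,a_{t_j+x}=a_{t_j}+xR_\delta A.
\]
This class equals $xk>0$ on $S_p$. By~\eqref{eq:star}, it is positive on the other components of a fixed $R_\delta A$-cycle. By~\eqref{eq:star} and Lemma~\ref{lem:current}, it is positive on every nonzero closed positive current with no mass on these spheres. Hence it tames $J'_p$, which means that $a_{t_j+x}$ tames $J^+_p$. By Corollary~\ref{cor:inflate}, so does $a_{s_j}$.

Restricting to a neighborhood of $W^+$ proves (1). Off $\Gamma$, both $a_{s_{j-1}}$ and $a_{s_j}$ tame $J'_p$, and hence so does $a_{t_j}$.

\emph{Step 3: forms vanishing on $S_p$.}
After a further restriction of the base, it suffices to work near a point $p\in W^+\cap\Gamma$. Contracting $S_p$ gives an almost complex orbifold, equal to $\bb C^2/\pm1$ near its singular point. The class $a_{t_j}$ descends to it, and we claim that it tames.

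Otherwise there is a nonzero closed positive current on the orbifold on which $a_{t_j}$ is nonpositive. Near the singular point it has an invariant plurisubharmonic potential. Pulling this potential back to the resolution gives a closed positive current $T$ for $J'_p$. Evaluating on a representative of $a_{t_j}$ that is zero near $S_p$ shows that $a_{t_j}\cdot[T]\leq0$. A nonzero closed positive current cannot be supported at a point, so $T$ is not a multiple of $S_p$. This contradicts~\eqref{eq:star}.

Let $\bar\alpha$ be an orbifold taming form in this class. In the flat coordinate $z\in\bb C^2$ we have $\bar\alpha-\eta_r=d\zeta$ with $\zeta=O(|z|)$. Take a cutoff $\rho$ with small support, equal to $1$ near $0$, such that $|z|\,|d\rho|$ is small. Subtracting $d(\rho\zeta)$, we may assume that $\bar\alpha=\eta_r$ near the singular point.

Trivialize the bundle near $p$ so that the Weinstein charts are constant. Let $\rho'(r)$ equal $1$ near $0$, with support where $\bar\alpha=\eta_r$. For $q\notin\Gamma$ near $p$, use~\eqref{eq:h} to form
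\[
\bar\alpha+\eta_{\rho'\cdot(h_{u(q)}-r)}.
\]
Where $\rho'=1$ this equals $\eta_{h_{u(q)}}$, and elsewhere it tends to $\bar\alpha$ as $q\to p$. So it is a smooth taming form for $J'_q$ that vanishes on $S_q$. Its class is $a_{t_j}$ by Mayer--Vietoris. This proves (2).
\end{proof}

\subsection{The monodromy}

\begin{proof}[Proof of Theorem~\ref{thm:normal}]
Fix $L\in\cc S$ and apply Proposition~\ref{prop:flop} for $j=1,\dots,N$. This gives $j$-admissible families over decreasing open sets.

\emph{Step 1: a path of spheres.}
In the last family, $a_{t_\infty}$ is positive on every component of an $A$-cycle, except a component of class $A$. For embedded components this holds because no $t_j$ exceeds $s_N$. For the others it holds because they meet $A$ nonnegatively. Since $a_{t_\infty}\cdot A=0$, every $A$-cycle is a single embedded sphere.

Lemma~\ref{lem:deform} now gives Lagrangian spheres $L_p$ and a function $e$ on a neighborhood of $W$, with $e^{-1}(0)=W$. At every point of $W\cap\partial\Sigma$ we have $\partial_ce<0$. Perturb $e$ in a compact subset of the interior, so that its zero set becomes a compact $1$-manifold, oriented by $(-\partial_ce,\partial_\lambda e)$. At all boundary points this vector has positive $\lambda$-component. So each arc joins the two sides of $\Sigma$, and the arc ending at $p_1$ starts at $p_0$.

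Let $\gamma$ be this arc, perturbed to be transverse to all the curves $\Gamma$. Let $P_j\colon X\to X$ be graded parallel transport along $\gamma$ in the $j$-th family. Then $P_0=\mathrm{id}$, and the spheres $L_p$ show that $L\simeq P_NL_0$. It remains to verify the recursion for $P_j$.

\emph{Step 2: the sphere $S_j$.}
The structure $J_{p_0}$ is integrable and is tamed by $a_{t_j}$. So the $(1,1)$-part of $a_{t_j}$ lies in the positive cone and is positive on curves, and it is a K\"ahler class~\cite[Chapter~VIII]{BHPV}. Let $\kappa$ be its Ricci-flat representative. With $F=F_{p_0}$, the class $a_{t_j}$ contains a taming form $\kappa+x\omega+yF$ with constant $x,y$.

The structure $J(\omega,\kappa+yF)$ is integrable, with N\'eron--Severi group $\bb Z\delta_j$. By Riemann--Roch it has a smooth rational curve $S_j$ of class $\pm\delta_j$. This sphere is special for $\ell\kappa+iF$, where the constant $\ell>0$ normalizes the volume. That form lies in $\cc C_0$, by Yau's theorem applied along a segment of K\"ahler classes.

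Orient $S_j$ by $\delta_j$. Since $F|_{S_j}$ is nowhere zero, we can grade $S_j$ so that it is above or below $J_{p_0}$. Put $b_j=0$ if it is above and $b_j=1$ if it is below. None of this depends on $L$.

\emph{Step 3: cancellation.}
Work in the family $J'$ whose flop is the $j$-th family. Remove from $\gamma$ a short interval around each crossing of $\Gamma$. On each remaining interval choose a smooth path of taming forms $\alpha_p$ of class $a_{t_j}$. By convexity and Proposition~\ref{prop:flop}(2), we may use the form of Step~2 at $p_0$, and forms vanishing on $S_p$ at the ends next to crossings. Put $K_p=J(\omega,\alpha_p)$. The triple $(\omega,\alpha_p,F'_p)$ is definite, so $F'_p$ is nowhere zero on any embedded $K_p$-sphere.

By Proposition~\ref{prop:persist}, $S_j$ continues through the first interval as a $K_p$-sphere, and it stays on the same side of $J'_p$. At the end of the interval it equals $S_p$, because $K_p$ has at most one sphere. Continue it across $\Gamma$ as $S_p$. It is above $J'_p$ when $u>0$ and below when $u<0$, so it changes side. After the crossing it is again a $K_p$-sphere, and we repeat the argument.

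We obtain a continuous family of graded spheres along $\gamma$, which starts at $S_j$ and equals $S_p$ at every crossing. So every twist contributed by this flop becomes $\tau_{S_j}^{\pm2}$ when transported back to $p_0$. The exponent is $-2$ for a passage from above to below, and $2$ for the reverse. Put $n_j=0$ if the final sphere is above $J_{p_1}$, and $n_j=1$ if it is below. The exponents telescope, giving
\[
P_j\simeq P_{j-1}\circ\tau_{S_j}^{2(b_j-n_j)}.
\]
The final sphere is graded isotopic to $P_{j-1}S_j$. Since $L$ is $J_{p_1}$-holomorphic and $\delta_j\cdot A<0$, Lemma~\ref{lem:degree}(2) shows that $n_j=1$ exactly when $HF^0(P_{j-1}S_j,L)\neq0$.
\end{proof}

\begin{remark}\label{rem:generic}
By the local Torelli theorem and the theorems of Yau and Moser, nearby forms in $\cc C$ are joined by smooth paths in $\cc C$, and all nearby normalized periods orthogonal to $[\omega]$ occur. Let $A$ be a root orthogonal to $[\omega]$. After a small change of $\Omega$ in $\cc C_0$, the complex structure of phase $\arg\int_A\Omega$ has N\'eron--Severi group $\bb ZA$. Then $A$ is the class of a special sphere. Positivity is an open condition, so this hypothesis of Theorem~\ref{thm:normal} can always be arranged.
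\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:isotopy}]
Isomorphic spheres $L,L'$ have the same class. Apply Remark~\ref{rem:generic} and Theorem~\ref{thm:normal} with $\cc S=\{L,L'\}$. By induction on $j$, the two spheres give the same $n_j$ and $P_j$. Hence $L\simeq P_NL_0\simeq L'$.
\end{proof}

\section{Stability}\label{sec:stab}

In this section all complex structures are integrable. We follow a filtration by special spheres along a path in $\cc C_0$, and then prove the remaining theorems.

\subsection{Reflections}

\begin{lemma}\label{lem:reflect}
Let $\Omega_k\to\Omega_*$ in $\cc C$. Let $C$ be a special sphere of phase $0$ for $\Omega_*$, with $\int_C\im\Omega_k\neq0$. For large $k$ there are $\Omega'_k\to\Omega_*$ in $\cc C$ and symplectomorphisms $f_k\simeq\tau_C^{\pm1}$ with $f_k^*\im\Omega'_k=\im\Omega_k$. In particular, $\tau_C$ preserves the component of $\Omega_*$.
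\end{lemma}

\begin{proof}
Let $J_k\to J_*$ be the complex structures of phase $0$. We use the elementary modification of the Kuranishi family of $J_*$ along $C$~\cite{BR}. It gives complex structures $J'_k\to J_*$ and biholomorphisms $f_k\colon(X,J_k)\to(X,J'_k)$ that act as $R_{[C]}$ on homology and converge smoothly to the identity away from $C$. The pushforward of $\im\Omega_k+i\omega$ converges to $\im\Omega_*+i\omega$, and its imaginary part has class $[\omega]$. By Moser's theorem we may assume that $f_k$ preserves $\omega$. Adjoining a Ricci-flat K\"ahler form near $\re\Omega_*$ gives $\Omega'_k$.

As $H^1(X\setminus C;\bb R)=0$, the map $f_k$ is isotopic to one supported in a Weinstein neighborhood of $C$. The compactly supported symplectic mapping class group of $T^*S^2$ is generated by the Dehn twist~\cite{SeiT}, so $f_k\simeq\tau_C^m$. By Lemma~\ref{lem:deform}, a small perturbation of $C$ is special for $\Omega_k$. Suppose it is above $J_k$. Then its image under $f_k$ is above $J'_k$, whereas a small perturbation of $C$ is below $J'_k$. By Lemma~\ref{lem:degree}(1), $HF^*(C,C[-m])$ lies in degrees $-1,0,1$. Thus $m=-1$. In the other case $m=1$.

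Finally, the real parts of $f_k^*\Omega'_k$ and $\Omega_k$ are K\"ahler for the same complex structure. So these forms lie in one component of $\cc C$ by Yau's theorem. Taking $\Omega_k=e^{i/k}\Omega_*$ proves the last claim.
\end{proof}

For $\Omega_*\in\cc C$ and $\theta_*\in\bb R$, let $\cc A(\Omega_*,\theta_*)\subset\cc D$ be the extension closure of the special spheres of phase $\theta_*$. By Lemma~\ref{lem:degree}(3), the only morphisms of nonpositive degree between these spheres are multiples of identities. So $\cc A(\Omega_*,\theta_*)$ is an abelian category of finite length whose simple objects are these spheres. It is the heart of a bounded $t$-structure on the triangulated category that they generate; see~\cite{AN,KY}.

\begin{lemma}\label{lem:near}
Fix $M>0$. For $(\Omega',\theta)$ close to $(\Omega_*,\theta_*)$, every special sphere for $\Omega'$ of phase $\theta$ and area at most $M$ lies in $\cc A(\Omega_*,\theta_*)$.
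\end{lemma}

\begin{proof}
By rotation and compactness, it suffices to treat special spheres $S_k$ of phase $0$ for $\Omega_k\to\Omega_*$, in a fixed class $B$, after passing to any subsequence. The class $B$ is effective for $J_*$. We show that $S_k$ lies in the triangulated category generated by the embedded $J_*$-spheres. We use induction on $\int_B\re\Omega_*$, which takes a discrete set of values on effective classes.

Since $B^2<0$, some embedded $J_*$-sphere $C$ has $B\cdot[C]<0$. If $\int_C\im\Omega_k=0$, then $C$ deforms to a $J_k$-curve by Lemma~\ref{lem:deform}. This curve must be $S_k$, so $S_k\simeq C$. Otherwise apply Lemma~\ref{lem:reflect}. The spheres $f_kS_k$ are special of phase $0$ for $\Omega'_k$, and their class $R_{[C]}B$ has smaller area. The claim for $S_k\simeq\tau_C^{\mp1}f_kS_k$ follows by induction.

By Lemma~\ref{lem:degree}(1), there are no morphisms of negative degree in either direction between $S_k$ and the simple objects. So $S_k$ lies in the heart.
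\end{proof}

\subsection{Filtrations}
Call an object $E$ \emph{rigid} if $\Hom^1(E,E)=0$. We use Mukai's lemma~\cite[Lemma~2.7]{HMS}. Suppose $E'\to E\to E''$ is exact, $\Hom^{\leq0}(E',E'')=0$ and $\Hom^{<0}(E'',E'')=0$. If $E$ is rigid, then so are $E'$ and $E''$.

\begin{lemma}\label{lem:rigid}
Let $Z$ be a stability function on $\cc A=\cc A(\Omega_*,\theta_*)$ in the sense of~\cite{Bri}. Every rigid $E\in\cc A$ has a filtration with $Z$-stable factors of nonincreasing phases, whose classes are roots.
\end{lemma}

\begin{proof}
Let $G\subset E$ be stable of maximal phase. Let $E'\subset E$ be a maximal subobject that is an iterated extension of copies of $G$. Then $\Hom^0(E',E/E')=0$, so $E'$ and $E/E'$ are rigid. Thus $\chi(E',E')>0$, and hence $\chi(G,G)>0$. But $\chi(G,G)=2-\dim\Hom^1(G,G)$ is even, so $[G]^2=-2$. Continue with $E/E'$.
\end{proof}

A \emph{special filtration} is a filtration whose factors $S_1,\dots,S_m$ are special spheres of nonincreasing phases. Its \emph{mass} is the sum of their areas. If a graded sphere $L$ has one, then the maps $S_1\to L$ and $L\to S_m$ are nonzero, because $\Hom^{-1}(S_i,S_j)=0$ for $i<j$. So Lemma~\ref{lem:degree}(1) gives
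\begin{equation}\label{eq:range}
\sup\theta_L\geq\theta_{S_1}\geq\theta_{S_m}\geq\inf\theta_L.
\end{equation}

\begin{prop}\label{prop:filter}
Let $\Omega_s$, $s\in[0,1]$, be a smooth path in $\cc C$. A graded sphere $L$ that is special for $\Omega_0$ has a special filtration for $\Omega_1$.
\end{prop}

\begin{proof}
Write $Z_s(E)=\int_{[E]}\Omega_s$. Choose $\ell$ so that
\[
|Z_s(C)-Z_t(C)|\leq\ell\,|s-t|\,|Z_t(C)|
\]
whenever $C$ is special for $\Omega_t$. Let $I$ be the set of $s$ for which $L$ has a special filtration of mass at most $e^{\ell s}|Z_0(L)|$. Then $0\in I$.

The set $I$ is closed. Indeed, the number of factors is bounded in terms of the mass, and their phases are bounded by~\eqref{eq:range}. Along a subsequence the classes are constant and the phases converge. Lemma~\ref{lem:near} then refines the filtration to a special filtration for the limit, with the limiting mass.

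It remains to show that $t\in I$ implies $s\in I$ for $s$ slightly larger than $t$. Group the factors at time $t$ by phase. By Mukai's lemma, each group forms a rigid object $E$ of some $\cc A=\cc A(\Omega_t,\theta)$. To treat one group, rotate so that $\theta=0$. For $s$ near $t$, the map $Z_s$ is a stability function on $\cc A$ whose phases are uniformly small.

Fix $M>\re Z_t(E)$. We claim that for $s$ near $t$, every $Z_s$-stable $G\in\cc A$ with $[G]^2=-2$ and $\re Z_s(G)\leq M$ is isomorphic to a special sphere for $\Omega_s$. Only finitely many classes occur, so we may use induction on $\re Z_s(G)$.

By Riemann--Roch, $[G]$ is effective for the complex structure of $\Omega_s$ of phase $\arg Z_s(G)$. Some component $C$ of this divisor has $[C]\cdot[G]<0$. It is a special sphere with $\re Z_s(C)\leq\re Z_s(G)$, and $C\in\cc A$ by Lemma~\ref{lem:near}. Suppose that $C$ is not $Z_s$-stable. Then Lemma~\ref{lem:rigid} gives a proper stable subobject of $C$ whose class is a root and whose phase is at least that of $C$. By induction this subobject is a special sphere, contrary to Lemma~\ref{lem:degree}(3). So $C$ and $G$ are stable of the same phase. As $\chi(C,G)>0$, duality gives a nonzero morphism between them in one direction. It is an isomorphism, which proves the claim.

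By the claim, Lemma~\ref{lem:rigid} gives a special filtration of each group $E$ at time $s$. These combine to a special filtration of $L$, since the phases have changed little. The class of each new factor is a sum of classes of old factors, with each old factor used once in total. By the triangle inequality the mass grows by a factor of at most $1+\ell(s-t)$. Hence $s\in I$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:HN}]
By Remark~\ref{rem:generic} and Theorem~\ref{thm:normal}, $L=fL_0$, where $L_0$ is special for some $\Omega'\in\cc C_0$. Here $f$ is isotopic to a product of twists along spheres that are special for forms in $\cc C_0$. By Lemma~\ref{lem:reflect}, $f_*\Omega'\in\cc C_0$, and $L$ is special for this form. Now apply Proposition~\ref{prop:filter} and~\eqref{eq:range}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
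Let $S_1,\dots,S_m$ be the factors given by Theorem~\ref{thm:HN}. They are positive, $\theta_{S_1}\geq\phi(L)$, and $HF^0(S_1,L)\neq0$. If $m>1$, then $\int_{S_1}\alpha<\int_L\alpha$, and $S_1$ violates both (2) and (3). So either condition implies that $L$ is isomorphic to $S_1$. Then $L\simeq S_1$ by Theorem~\ref{thm:isotopy}, which is (1).

Conversely, let $L\simeq L_0$ with $L_0$ special. By Lemma~\ref{lem:degree}(1), the induced grading of $L_0$ is the constant $\phi(L)$. So (3) follows from Lemma~\ref{lem:degree}(3). For (2), take a triangle $S\to L\to Q$ as in Definition~\ref{def:stable}. Let $S'$ be the first factor in a special filtration of $S$. Since $\Hom^{-1}(S',Q)=0$, the composite $S'\to S\to L$ is nonzero. Also $\int_{S'}\alpha\leq\int_S\alpha<\int_L\alpha$, so $[S']\neq[L]$. By (3) we get $\phi(S)\leq\theta_{S'}<\phi(L)$.

Uniqueness holds as in~\cite[Section~5.3]{TY}. Two special spheres of class $[L]$ are holomorphic for the same complex structure and have intersection number $-2$, so they coincide.
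\end{proof}

\appendix
\section{Positive currents and inflation}\label{app}

The results here are versions of inflation~\cite{LM} and of the decomposition of a positive current along a curve. Taming cones are studied more generally in~\cite{OAI}. We include proofs because our curves may be singular and our forms are only taming.

Let $J$ be an almost complex structure on $X$, with a Hermitian metric. A \emph{positive current} has the form $T(\eta)=\int\eta(\xi)\,d\mu(\xi)$, where $\mu$ is a finite measure on the bundle of complex lines, regarded as unit bivectors. We also write $\mu$ for the image of this measure on $X$. By Sullivan's Hahn--Banach argument~\cite{Sul}, a class tames $J$ if and only if it is positive on every nonzero closed positive current. The same argument applies on a compact orbifold.

\begin{lemma}\label{lem:current}
Let $C_1,\dots,C_k$ be distinct simple $J$-spheres. Every closed positive current can be written as $T=T'+\sum m_iC_i$ with $m_i\geq0$, where $T'$ is closed, positive, and has no mass on any $C_i$. Moreover, $[T']\cdot[C_i]\geq0$.
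\end{lemma}

\begin{proof}
It suffices to treat one sphere $C$. Take a Mathai--Quillen Thom form of $TX$~\cite{MQ}, supported on vectors of length less than $\ep$, with fiber density $\ep^{-4}\rho(|v|/\ep)$. Here $\rho\geq0$, and $\rho>0$ on $[0,1/2]$. Transfer it to $X\times X$ by the exponential map. On unit bivectors $\xi,\xi'$ at points a distance $d<\ep$ apart, its value is
\[
\ep^{-4}\rho(d/\ep)\,\xi\wedge\xi'+O(\ep^{-2}),
\]
where tangent spaces are compared by parallel transport. For unit simple bivectors,
\[
2\,\xi\wedge\xi'=|\xi-\xi'|^2-2|(\xi-\xi')^+|^2.
\]
The self-dual part of a complex line depends only on its base point, so the last term is $O(d^2)$. Evaluate the Thom form on $T\times C$. Since $C$ has area $O(\ep^2)$ in every $\ep$-ball, there are constants $c_1,c_2>0$ with
\begin{equation}\label{eq:tilt}
[T]\cdot[C]\geq c_1\ep^{-4}\iint_{d<\ep/2}|\xi-\xi'|^2\,d\mu\,d\!\Area_C-c_2\,\mu\{\operatorname{dist}(\cdot,C)<\ep\}.
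\end{equation}
If $\mu(C)=0$, letting $\ep\to0$ gives $[T]\cdot[C]\geq0$. It remains to construct the decomposition.

Near a smooth point of $C$, choose coordinates $(x,y)\in\bb R^2\times\bb R^2$ with $C=\{y=0\}$. By~\eqref{eq:tilt}, locally
\begin{equation}\label{eq:tilt2}
\int_{|y|<\ep}\bigl|\,dy|_\xi\bigr|^2\,d\mu=O(\ep^2).
\end{equation}
In particular, $\xi=TC$ almost everywhere over $C$. Let $\rho_\ep(y)$ be a cutoff at scale $\ep$, and let $\zeta$ be a $1$-form supported in the chart. By~\eqref{eq:tilt2} and Cauchy--Schwarz,
\[
|T(\rho_\ep d\zeta)|=|T(d\rho_\ep\wedge\zeta)|\leq\mathrm{const}\cdot\mu\{0<|y|<\ep\}^{1/2}\longrightarrow0.
\]
So the restriction of $T$ to the smooth locus of $C$ is closed there. This locus is connected, so the restriction is $mC$ for a constant $m\geq0$.

Finally, $T$ has no atoms. To see this at a point, take a cutoff $\rho_\ep$ around the point and a form $\zeta$ vanishing there with $d\zeta$ taming. Then $T(\rho_\ep d\zeta)=-T(d\rho_\ep\wedge\zeta)$ is bounded by a constant times the mass of the punctured $\ep$-ball, which tends to zero. Since $C$ has finitely many singular points, $T-mC$ is closed, positive, and has no mass on $C$.
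\end{proof}

\begin{corollary}\label{cor:inflate}
Let $J$ be a skew structure tamed by a class $b$, and fix an $A$-cycle. Let $t\geq0$, and suppose that $b+tA$ is nonnegative on its embedded components. Then $b+tA$ is positive on every closed positive current, except for combinations of the embedded components on which it vanishes. If there are no such components, then $b+tA$ tames $J$.
\end{corollary}

\begin{proof}
Decompose a current along the components of the cycle, as in Lemma~\ref{lem:current}. Then $A\cdot[T']\geq0$. A component $C$ that is not embedded has $[C]^2\geq0$, and hence $A\cdot[C]\geq0$. So on each of these terms $b+tA$ is at least $b$.
\end{proof}

\end{document}
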